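\documentclass[a4paper,10pt,notitlepage]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\mathrm{i}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\title{Dyson's threefold way in nearest-neighbour qubit chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gaussian ensembles of time-independent Hamiltonians are constructed for a ring of $L$ spin-half particles with nearest-neighbour interactions. We prove that the level spacing statistics of a single sample, taken over the whole spectrum, converge to those of the Gaussian Orthogonal Ensemble for even $L$, the Gaussian Symplectic Ensemble for odd $L$, and the Gaussian Unitary Ensemble once local fields are added. This is the pattern found numerically by Keating, Linden and Wells. The ensembles have $O(L)$ random parameters. Their couplings lie on three widely separated scales, and the case of identically distributed couplings remains open.
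\end{abstract}

\section{Introduction}
Dyson's threefold way \cite{Dyson} predicts that the level statistics of a complicated quantum system are those of the Gaussian Orthogonal, Symplectic or Unitary Ensemble (GOE, GSE, GUE), according to whether it has an antiunitary symmetry of square $+1$, one of square $-1$, or none. For spin chains the prediction is hard to justify, because a matrix with $2^L$ rows is then determined by only $O(L)$ numbers.

Keating, Linden and Wells \cite{KLW} studied the ring of qubits with Hamiltonian
\begin{equation}\label{klw}
 \sum_{j=1}^L\sum_{a,b=1}^3\alpha_{a,b,j}\,\sigma_j^{(a)}\sigma_{j+1}^{(b)}
\end{equation}
and independent, identically distributed Gaussian coefficients. They proved that the density of states is asymptotically Gaussian. Numerically they found GOE spacings for even $L$, GSE spacings between Kramers pairs for odd $L$, and GUE spacings when one-site terms are included.

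We prove this trichotomy for explicit centred Gaussian measures on the same space of Hamiltonians. The spins are qubits, there is no driving, and every eigenvalue is counted. The coefficients are not identically distributed, and we do not settle the problem for the measure used in \cite{KLW}. In our ensembles the spectrum splits into about $2^{L/2}$ narrow bands. Each band has a Gaussian profile and contains about $2^{L/2}$ levels.

Earlier analytical work concerns coarser statistics. For Hamiltonians with few parameters, the density of states is treated in \cite{KLW,ES} and local laws far above the level spacing in \cite{BC}. The ramp of the spectral form factor has been derived for driven chains, at large local dimension \cite{CDC} and at a self-dual point \cite{BKP}. Closest to our aim is the work of Ippoliti \cite{Ipp}, who obtained a ramp in one symmetry sector of a static ladder and asked for an example on the entire Hilbert space. Pozsgay \cite{Poz} observed Wigner--Dyson statistics numerically in selected sectors of an integrable chain. We know of no published proof of convergence of the spacing distribution for a static qubit chain in any of the three classes.

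The proof uses several known ideas. The chain is a perturbed compass chain \cite{BDO}. A many-spin term arises in it at high order, as in perturbative gadgets \cite{JF}, and is computed in the same way as the end-mode splitting in \cite{Kit}. The unperturbed levels in a band are those of the number partitioning problem, and the counting in Lemma \ref{moments}(a) follows the proofs of their Poisson statistics \cite{BCMN,BK}. The main new step is to show that the deterministic matrix elements between nearby levels behave as independent signs, while the exponentially many other levels only cause a shift. This leads to a Rosenzweig--Porter matrix \cite{RP}. Universality for such matrices is known for a GOE or GUE perturbation \cite{LSY}, and local laws for a Wigner perturbation \cite{Ben,CEH}. Our entries are non-Gaussian, non-isotropic and possibly quaternionic, so we give a proof. It follows the three-step strategy \cite{EY}, with moment matching \cite{TV}, quantum ergodicity as a route to universality \cite{BEYYband}, and the coupling of Dyson Brownian motions from \cite{BEYY}.

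Section \ref{model} defines the ensembles. Section \ref{results} states the theorem and reduces it to an effective ensemble, which is analysed in Sections \ref{eff} and \ref{rp}. Open problems are collected in Section \ref{dis}, and a deterministic lemma is proved in the appendix.

\section{The random matrix ensembles}\label{model}
Let $X_j,Y_j,Z_j$ denote the Pauli matrices $\sigma_j^{(1)},\sigma_j^{(2)},\sigma_j^{(3)}$ on a ring of $L$ qubits, with site $0$ identified with site $L$. Write $L=2n+\ell$ with $\ell\in\{4,5\}$, and put $N=2^n$. Define
\begin{equation}\label{H}
 H_L=\sum_{d=1}^nJ_dZ_{2d-1}Z_{2d}+\gamma\sum_{d=0}^nJ_dX_{2d}X_{2d+1}
 +\frac{\mu}{\sqrt2}\sum_{d=1}^nh_d(X_{2d-1}+Y_{2d-1})X_{2d}+\mu A,
\end{equation}
where
\[
 A=\sum_{j=2n+1}^{L-1}\sum_{a,b=1}^3\alpha_{a,b,j}\,\sigma_j^{(a)}\sigma_{j+1}^{(b)}
\]
acts on the last $\ell$ sites. The ensemble $H_L^{(local)}$ is obtained by adding $\sum_{j>2n}\sum_a\alpha_{a,j}\sigma_j^{(a)}$ to $A$. All the variables $J$, $h$ and $\alpha$ are independent standard normals. The scales are
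\begin{equation}\label{scales}
 \gamma=10^{-n},\qquad \mu=\frac{\gamma^{n+1}}{\kappa}\sqrt{\frac Nn},\qquad
 \kappa=\kappa_n\to\infty,\qquad \kappa\le n^{c_0},
\end{equation}
where $c_0=10^{-6}$. No exponent in this paper has been optimised.

The matrix $H_L$ has the form (\ref{klw}). It therefore commutes with time reversal, whose square is $(-1)^L$, and for odd $L$ its eigenvalues come in Kramers pairs \cite{KLW}. Each pair will be counted once. To each case we attach an index $\beta$, a division algebra $\F$ of real dimension $\beta$, and an integer $p$:
\[
\begin{array}{l|ccc}
 &\beta&\F&p\\\hline
 H_L,\ L\text{ even}&1&\R&16\\
 H_L^{(local)}&2&\mathbb C&2^\ell\\
 H_L,\ L\text{ odd}&4&\mathbb H&16
\end{array}
\]
In a suitable basis, $A$ and $B=X_{2n+1}X_L$ are $p\times p$ Hermitian matrices over $\F$.

Divide the ordered levels $\lambda_1\le\lambda_2\le\cdots$ into $N$ consecutive \emph{bands} of $pN$ levels. Let $\bar\lambda_i$ be the mean of the band containing $\lambda_i$, and let $\phi$ be the standard normal density. For fixed $r\ge1$, the vectors of unfolded spacings are
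\begin{equation}\label{unfold}
 \frac{pN}{\mu\sqrt n}\,\phi\Big(\frac{\lambda_i-\bar\lambda_i}{\mu\sqrt n}\Big)\,
 \big(\lambda_{i+1}-\lambda_i,\dots,\lambda_{i+r}-\lambda_{i+r-1}\big).
\end{equation}
Let $\nu_{\beta,r}$ be the limiting law of $r$ consecutive bulk spacings, with mean one, in the Gaussian ensemble of index $\beta$.

\section{The threefold way}\label{results}
\begin{theorem}[Level spacing statistics of the chain]\label{main}
In each of the three cases and for every $r$, the empirical distribution of the vectors (\ref{unfold}) over the whole spectrum converges weakly, in probability, to $\nu_{\beta,r}$ as $L\to\infty$.
\end{theorem}

The case $r=2$ gives a statement that involves no unfolding:

\begin{corollary}[Ratios of consecutive spacings]
The empirical distribution of all the ratios $(\lambda_{i+2}-\lambda_{i+1})/(\lambda_{i+1}-\lambda_i)$ converges in probability to the GOE law for $H_L$ with $L$ even, to the GSE law for $H_L$ with $L$ odd, and to the GUE law for $H_L^{(local)}$.
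\end{corollary}

The idea is that each strong bond in (\ref{H}) leaves one qubit free. A virtual excitation travelling round the ring flips all the free qubits at once. In the eigenbasis of the $h$ terms this flip is a Hadamard transform, which connects any two configurations with an amplitude of the same size.

Call a pair $A,B$ of $p\times p$ Hermitian matrices over $\F$ \emph{generating} if $A$ has $p$ distinct eigenvalues, $B^2=1$, and $A$ and $B$ generate $M_p(\F)$ as a real algebra. Let $S$ be the $n$-fold tensor power of $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ and set
\begin{equation}\label{M}
 M(A,B)=\sum_{d=1}^nh_dZ_d\otimes1+1\otimes A+\frac{\kappa J_0\sqrt n}{N}\,S\otimes B .
\end{equation}

\begin{theorem}[Level spacing statistics of the effective ensemble]\label{effective}
Fix $p\ge1$ and a generating pair, and let $\kappa$ satisfy (\ref{scales}). Then the conclusion of Theorem \ref{main} holds for the $pN$ eigenvalues of $M(A,B)$, with $\mu=1$ and $\bar\lambda_i=0$ in (\ref{unfold}).
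\end{theorem}

Theorem \ref{main} follows by conditioning on $A$ and combining Theorem \ref{effective} with the next two lemmas.

\subsection{Band structure}
\begin{lemma}[Effective Hamiltonian]\label{bands}
With probability tending to one, in every band the numbers $(\lambda_i-\bar\lambda_i)/\mu$ equal the eigenvalues of $M(A,B)$ or of $M(A,-B)$, up to a uniform error $o(1/N)$.
\end{lemma}

\begin{proof}
Write the Hamiltonian as $H=H_0+\mu V$, where $H_0$ consists of the first two sums in (\ref{H}). Let $H_Z$ be the first sum. With probability tending to one, $\|V\|\le n^2$, all $|J_d|\le n$, and $|\sum_{d\ge1}\epsilon_dJ_d|\ge4^{-n}$ for all non-zero $\epsilon\in\{0,\pm1\}^n$. The $N$ eigenvalues of $H_Z$ are then at least $2\cdot4^{-n}$ apart.

Put $Q_{2d+1}=X_{2d}X_{2d+1}$ and $Q_{2d}=Z_{2d-1}Z_{2d}$. Among $Q_1,\dots,Q_{2n+1}$, neighbours anticommute and all other pairs commute. Hence $c_1=Z_0$ and $c_{j+1}=-\im c_jQ_j$ are anticommuting Hermitian involutions with $Q_j=\im c_jc_{j+1}$, and
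\[
 H_0=\im\sum_{d,d'=0}^n\mathcal B_{dd'}\,c_{2d+1}c_{2d'+2},\qquad
 \mathcal B_{dd}=\gamma J_d,\quad \mathcal B_{d,d-1}=-J_d,
\]
with $\mathcal B$ bidiagonal. Its singular value decomposition gives $H_0=\sum_{d=0}^ne_d\tau_d$. Here the $\tau_d$ are independent commuting involutions whose product is $\pm P$, where $P=Q_1Q_3\cdots Q_{2n+1}$. The singular values can be labelled so that $e_d=|J_d|+O(\gamma n)$ for $d\ge1$. Their product is $|\det\mathcal B|$, so
\[
 e_0=\gamma^{n+1}|J_0|(1+O(\delta)),\qquad \delta=n^2(2/5)^n .
\]

Let $\Pi$ project onto a joint eigenspace of $\tau_1,\dots,\tau_n$. On it, $H_0$ is a constant plus $\pm e_0P$. By comparing dimensions, $\Pi$ is the spectral projection of $H_0$ onto the cluster near one eigenvalue of $H_Z$. If $\Pi_Z$ is the corresponding projection for $H_Z$, the contour integral formula gives $\|\Pi-\Pi_Z\|=O(\delta)$.

Since $V$ commutes with $H_Z$, deleting the blocks of $H$ between $\Pi$ and $1-\Pi$ moves the eigenvalues by $O(\mu\delta n^2)$. The isometry $\Pi\Pi_Z(\Pi_Z\Pi\Pi_Z)^{-1/2}$ commutes with $P$ and is within $O(\delta)$ of $\Pi_Z$. It carries $\Pi H\Pi$ to a constant plus $\pm e_0P+\mu V+O(\mu\delta n^2)$ on the range of $\Pi_Z$.

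On this range $X_{2d-1}X_{2d}$ and $Y_{2d-1}X_{2d}$ are anticommuting Pauli matrices of the $d$th of $n$ qubits. Choose a basis in which they are $(Z+X)/\sqrt2$ and $(Z-X)/\sqrt2$. Then $V=\sum h_dZ_d+A$ and $P=N^{-1/2}S\otimes B$. The lemma follows, as $\delta n^2=o(1/N)$ and $M(A,\pm B)$ is traceless.
\end{proof}

\subsection{The symmetry class}
\begin{lemma}[Generic pairs are generating]
In each of the three cases, the pair $A$, $B=X_{2n+1}X_L$ is almost surely generating.
\end{lemma}

\begin{proof}
Relabel the last sites $1,\dots,\ell$. Distinctness of the eigenvalues and generation each fail only on an algebraic set of coefficients, so one example of each suffices. For the first, take a generic combination of $X_1X_2$, $Z_1Z_2$, $X_3X_4$ and $Z_3Z_4$, or of the $Z_j$ if local terms are allowed.

For the second, rotate the end spins so that $B=\frac12(X_1+Y_1)(X_\ell+Y_\ell)$. Let
\[
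 A'=Y_1Y_2,\qquad A''=Y_{\ell-1}Y_\ell,\qquad A'''=(X_1+Z_1)X_2+Y_2Y_3+X_{\ell-1}(X_\ell+Z_\ell).
\]
Add $X_3Y_4$ to $A'''$ if $\ell=5$, and add $Y_1$ if local terms are allowed. The three operators commute. So if $A$ is a generic combination of them, each belongs to the real algebra $\mathfrak A$ generated by $A$ and $B$.

If $\mathfrak A$ contains a non-zero multiple of a Pauli string $Q$, then every element of $\mathfrak A$ splits within $\mathfrak A$ into parts commuting and anticommuting with $Q$. Splitting $B$ by $A'$ and $A''$ gives $X_1X_\ell$, $Y_1X_\ell$ and $X_1Y_\ell$, and hence $\im Z_1$ and $\im Z_\ell$. Splitting $A'''$ by $Z_1$, $Z_\ell$ and $X_1X_\ell$ isolates $X_1X_2$. Splitting also by $X_1X_2$ isolates every term of $A'''$.

Products of these strings give a non-zero multiple of every Pauli string, so $\dim_\R\mathfrak A\ge4^\ell$. For $\beta=1,4$ this is the dimension of $M_{16}(\F)$. For $\beta=2$ the algebra contains both $Y_1$ and $X_1X_2\cdot Z_1X_2=-\im Y_1$, so it contains $\im$ and equals $M_p(\mathbb C)$.
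\end{proof}

\subsection{A star of qubits}
On a star the bands can be avoided. The Ising central spin Hamiltonian
\[
 \kappa J_0\sqrt{n/N}\,X_0+\frac1{\sqrt2}\sum_{j=1}^nh_j(X_j+Z_0Z_j)
\]
commutes with $X_0X_1\cdots X_n$. In either sector, $X_j$ and $Z_0Z_j$ are Pauli matrices of $n$ qubits and $X_0=\pm X_1\cdots X_n$. The Hamiltonian is therefore unitarily equivalent there to $M(0,\pm1)$, and has GOE statistics by Theorem \ref{effective}.

\section{The effective ensemble}\label{eff}
For a Hermitian matrix $M$ and an interval $\Delta$, let $\Xi(M,\Delta)$ be the point process of eigenvalues of $M-E$, with $E$ independent and uniform on $\Delta$. Let $\mathrm{Sine}_\beta$ be the bulk limit of the Gaussian ensemble, scaled to have density $p$. We write $\Xi\simeq\Xi'$ if the two processes can be coupled, and their points labelled in order, so that for each fixed $R$ the largest distance between corresponding points, one of which lies in $[-R,R]$, tends to zero in probability. If one of two such processes converges in law, the other has the same limit.

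Fix $x\ne0$. Constants may depend on $x$, $A$ and $B$. Put
\[
 k=\kappa\phi(x),\qquad W=\lceil k^{600}\rceil\le n^{1/200},\qquad \Delta_k=[-k^{5/2},k^{5/2}].
\]
Diagonalise $A$, with eigenvalues $A_1,\dots,A_p$. For $s\in\{\pm1\}^n$ let $y_s=h\cdot s/\sqrt n$. Then
\begin{equation}\label{rescaled}
 \frac{N\phi(x)}{\sqrt n}\big(M(A,B)-x\sqrt n\big)=\xi+J_0kU,\qquad
 \xi_{s,a}=N\phi(x)\Big(y_s+\frac{A_a}{\sqrt n}-x\Big),\qquad U=S\otimes B,
\end{equation}
with $\xi$ diagonal. The plan is to show that only the levels with $|\xi_{s,a}|\le W$ matter and that the signs $S_{st}$ between them are independent. The following theorem, proved in Section \ref{rp}, then applies.

Call a family of points $\xi_i\in[-W,W]$ with labels $a(i)\in\{1,\dots,p\}$ \emph{regular} if $[-W,W]$ can be cut into intervals $\Delta$ with $k\le|\Delta|\le2k$, in each of which the number of points with any given label is within $k^{3/4}$ of $|\Delta|$. For a real symmetric matrix $g$, put $(g\circ B)_{ij}=g_{ij}B_{a(i)a(j)}$.

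\begin{theorem}[Universality for a block Rosenzweig--Porter matrix]\label{RP}
Let $(A,B)$ be generating, and let $\tilde S$ be a symmetric matrix of independent uniform signs, independent of $J_0$. As $k\to\infty$, the conditional law of $\Xi(\xi+J_0k\,\tilde S\circ B,\Delta_k)$ given $J_0$ converges in probability to $\mathrm{Sine}_\beta$, uniformly over regular $\xi$.
\end{theorem}

\subsection{Independence of the signs}
Let $\sum^*$ denote a sum over tuples $(s^1,\dots,s^r)$ with $s^i\neq\pm s^j$ for $i\ne j$. The vector $(y_{s^i})$ is Gaussian with covariance $Q_{ij}=s^i\cdot s^j/n$, and we write $p_Q$ for its density when it exists. A tuple is \emph{typical} if $|Q_{ij}|\le n^{-1/3}$ for $i\ne j$. A \emph{character} $\chi$ is the product of $S_{s^is^j}$ over a non-empty set of pairs $i\le j$. For $f\ge0$ put $[f]=N\int f+\sup f$.

\begin{lemma}[Correlations of the unperturbed levels]\label{moments}
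Let $n$ be large and $r\le n^{1/20}$. Let $\mathcal F=\mathcal F(y_{s^1},\dots,y_{s^r})$ satisfy $|\mathcal F|\le\prod_if_i(y_{s^i})$, and put $\mathcal P=\prod_i[f_i]$.
\begin{enumerate}
\item[(a)] $\E\sum^*|\mathcal F|\le2\mathcal P$, and non-typical tuples contribute at most $e^{-n^{1/4}}\mathcal P$.
\item[(b)] $|\E\sum^*\chi\mathcal F|\le e^{-n^{1/5}}\mathcal P$ for every character $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For typical tuples $p_Q\le1$. For any linearly independent tuple $nQ$ is a non-singular integer matrix, so $p_Q\le n^{r/2}$. By Hoeffding's inequality the proportion of non-typical tuples is at most $r^2e^{-n^{1/3}/2}$. This deals with the independent tuples.

In a dependent tuple choose a basis, of size $r'<r$. The coefficients expressing the other members are determined by $r'$ coordinates of the tuple, so there are at most $2^{r+r^2}$ choices of basis positions and coefficients. Each other member has at least two non-zero coefficients. The corresponding linear form therefore equals $\pm1$ on at most three quarters of $\{\pm1\}^{r'}$, since the four numbers $c\pm c'\pm c''$ take at least three values when $c'c''\ne0$. So each choice allows at most $(3/4)^nN^{r'}$ tuples. Integrating over the basis variables and bounding the other $f_i$ by their suprema gives a total of at most $2^{r+r^2}(3/4)^nn^{r/2}\mathcal P$.

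(b) Identify $\{\pm1\}$ with the field of two elements. Then $\chi$ is a product over the $n$ coordinates of factors $(-1)^{\pi}$, where $\pi$ is a non-constant polynomial of degree at most two in $r$ bits. Such a polynomial takes each value with probability at least $1/4$. Hence, averaged over all tuples, $\chi$ times a monomial of degree $j$ in the $Q_{ii'}$ has modulus at most $2^{j-n}$.

For real $y$, the function $p_Q(y)$ is analytic and bounded by $1$ in the complex polydisc $|Q_{ii'}|\le1/(4r)$, $i<i'$. By Cauchy's estimate, the moduli of its Taylor coefficients of degree $j$ sum to at most $(4r^3)^j$. Let $j_0=\lceil n^{1/4}\rceil$. On typical tuples the terms of degree at least $j_0$ sum to at most $2^{-j_0}$. So the average of $\chi\,p_Q(y)\mathbf 1_{\rm typical}$ over all tuples is bounded, uniformly in $y$, by
\[
 2^{-j_0}+n^{j_0}\big(2^{j_0-n}+r^2e^{-n^{1/3}/2}\big).
\]
Integrate against $N^r\mathcal F$ and use (a).
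\end{proof}

\begin{lemma}[Signs in a window]\label{signs}
Let $\Omega\subset\R$ satisfy $N|\Omega|\le CW$ and $\Omega\cap(-\Omega)=\emptyset$. List the $s$ with $y_s\in\Omega$ as $s^1,\dots,s^K$, in increasing order of $y_s$. Replacing $(S_{s^is^j})_{i\le j}$ by independent uniform signs changes the joint law of these signs and the $y_{s^i}$ by $o(1)$ in total variation.
\end{lemma}

\begin{proof}
We have $\mathbb P(K>W^2)\le C/W$. By Fourier inversion on the group of signs, it suffices to bound $|\E\mathbf 1_{K=r}\chi\mathcal F|$ for $r\le W^2$, characters $\chi$ and $|\mathcal F|\le1$, and to sum over the at most $W^22^{W^4}$ pairs $(r,\chi)$.

Write $\mathbf 1_{K=r}\chi\mathcal F$ as a sum over increasing $r$-tuples in the window, and insert
\[
 \mathbf 1_{K=r}=\sum_{j<R}(-1)^j\binom{K-r}{j}+O\left(\binom{K-r}{R}\right),\qquad R=W^5 .
\]
The $j$th term is a sum over $(r+j)$-tuples to which Lemma \ref{moments}(b) applies, and Lemma \ref{moments}(a) bounds the remainder. The result is $O\big((CW)^{2R}(Re^{-n^{1/5}}+1/R!)\big)=O(e^{-R})$, which is sufficient.
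\end{proof}

\subsection{Removal of the distant levels}
For a real diagonal matrix $\xi$, let $D$ be diagonal with entries $D_i=\max(1,|\xi_i|)$, and put $\|U\|_D=\|D^{-1/2}UD^{-1/2}\|$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}[Truncation]\label{trunc}
Let $w$ exceed an absolute constant, and let $|k|\le w^{1/200}$. Put $I=\{i:|\xi_i|\le w\}$, $F=\{i:|\xi_i|>w\}$ and $F'=\{i:w^{1/20}<|\xi_i|\le w\}$. Suppose that the Hermitian matrices $U$ and $\Gamma$ satisfy
\begin{equation}\label{hyp}
\begin{gathered}
 \|U\|_D\le w^{1/50},\qquad \|U_{FF}\|_D\le w^{-1/5},\qquad \|U_{F'F'}\|_D\le w^{-1/100},\\
 \|U_{IF}\xi^{-1}U_{FI}-\Gamma\|_D\le w^{-1/5}.
\end{gathered}
\end{equation}
Let $\mathcal N(\lambda)$ be the number of eigenvalues of $\xi+kU$ below $\lambda$, minus the number of negative $\xi_i$. Define $\mathcal N_I$ in the same way for the block $I$. For real $b$ put $\delta=w^{-1/40}+k^2\|\Gamma-b\|$. Then
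\[
 \mathcal N_I(\lambda+k^2b-\delta)\le\mathcal N(\lambda)\le\mathcal N_I(\lambda+k^2b+\delta)
 \qquad\text{whenever }|\lambda|+k^2|b|+\delta\le w^{1/200}.
\]
\end{lemma}

\begin{lemma}[Reduction to a window]\label{window}
For the matrix (\ref{rescaled}) let $I_0=\{(s,a):|\xi_{s,a}|\le W\}$. Then $\Xi(\xi+J_0kU,\Delta_k)\simeq\Xi\big((\xi+J_0kU)_{I_0I_0},\Delta_k\big)$.
\end{lemma}

\begin{proof}
Put $w_0=W$ and $w_{j+1}=\min(\exp w_j^{1/100},n^{100})$ until $w_m=n^{100}$, and put $w_{m+1}=4^n$. Then $m=O(\log n)$, and $\sum_jw_j^{-c}=O(W^{-c})$ for each $c>0$. With probability tending to one, all $|\xi_{s,a}|\le w_{m+1}$. For each $j\le m$ we verify (\ref{hyp}) with $w=w_j$ for the block $\{|\xi_{s,a}|\le w'\}$, where $w'=w_{j+1}$. Note that $\log w'\le2w^{1/100}$.

Let $\Sigma_0=\sum D_{s,a}^{-1}$, summed over this block. Then $\|U\|_D\le\Sigma_0$, and $\E\Sigma_0^3\le C\log^3w'$ by Lemma \ref{moments}(a). For a real function $f$ with $|f(\xi)|\le|\xi|^{-1}\mathbf 1_{w<|\xi|\le w'}$, consider the sum over the block
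\[
 \mathcal Y=\sum_{a,a',c}\ \sum_{s\ne\pm t}D_{s,a}^{-1}D_{t,a'}^{-1}\Big(\sum_uf(\xi_{u,c})S_{su}S_{ut}\Big)^2 .
\]
The terms $u\in\{\pm s,\pm t\}$ contribute at most $4/w$ to the inner sum. Remove them and expand the square as a sum over $u,v$. The terms $v=\pm u$ are bounded using $f^2$, and have expectation at most $Cw^{-1}\log^2w'$ by Lemma \ref{moments}(a). The others carry the character $S_{su}S_{ut}S_{sv}S_{vt}$, and are negligible by Lemma \ref{moments}(b). Hence
\begin{equation}\label{Y}
 \E\mathcal Y\le Cw^{-1}\log^2w'.
\end{equation}

First take $f=1/|\xi|$ on $F$. Bounding the fourth power of a norm by the trace of the fourth power gives $\|U_{FF}\|_D^4\le C\mathcal Y+C\Sigma_0^3/w$, where the last term accounts for $t=\pm s$. So $\E\|U_{FF}\|_D^4\le Cw^{-1}\log^3w'$. In the same way, $\E\|U_{F'F'}\|_D^4\le Cw^{-1/20}\log^3w$.

Next take $f=1/\xi$ on $F$, and let $\Gamma$ be the diagonal part of $U_{IF}\xi^{-1}U_{FI}$. Distinct elements $(s,a)$ and $(t,a')$ of $I$ have $s\ne\pm t$, because the $A_a$ are distinct and $x\neq0$. So the square of the last norm in (\ref{hyp}) is at most $C\mathcal Y$. By Markov's inequality, (\ref{hyp}) fails with probability $O(w^{-1/200})$.

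It remains to compare $\Gamma$ with a scalar. Since $B^2=1$, its entries $\sum_c|B_{ac}|^2b_c$ are convex combinations of the numbers $b_c=\sum_uf(\xi_{u,c})$. With $x'=x-A_c/\sqrt n$, define
\[
 b_c^{(q)}=\frac1{\phi(x)}\int_{w/(N\phi(x))}^{w'/(N\phi(x))}\frac{\phi^{(q)}(x'+y)-\phi^{(q)}(x'-y)}{y}\,dy=O(1).
\]
Then $\E b_c=b_c^{(0)}=b\,\mathbf 1_{j=m}+O(n^{-1/2})$, where $b$ is the integral over $(0,\infty)$ with $q=0$ and $x'=x$. In $\E b_c^2$, equal or opposite pairs contribute $O(1/w)$ and other non-typical pairs are negligible. For typical pairs,
\[
 p_Q(y,y')=\sum_{q=0}^6\frac{Q_{12}^q}{q!}\phi^{(q)}(y)\phi^{(q)}(y')+O(n^{-7/3}).
\]
As $\int|f|=O(n)$, these pairs contribute $(b_c^{(0)})^2+O(n^{-1/3})$. Therefore
\[
 \E\|\Gamma-b\,\mathbf 1_{j=m}\|\le C(w^{-1/2}+n^{-1/6}).
\]

Apply Lemma \ref{trunc}, with $J_0k$ in place of $k$, for $j=m,m-1,\dots,0$. The range $|\lambda|\le2k^{5/2}$ is allowed because $W^{1/200}\ge k^3$. The errors $\delta$ have a sum tending to zero in probability. The total shift $J_0^2k^2b$ is $o(|\Delta_k|)$, so it is absorbed by the uniform variable $E$.
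\end{proof}

\subsection{Proof of Theorem \ref{effective}}
We first check regularity. Cut $[-W,W]$ into intervals $\Delta$ with $k\le|\Delta|\le2k$. By Lemma \ref{moments}(a), the number of $\xi_{s,a}\in\Delta$ with a given label has $q$th factorial moment $|\Delta|^q(1+O(n^{-1/3}))$ for each fixed $q$. Comparison with a Poisson variable shows that its moment of order $2400$ about $|\Delta|$ is $O(k^{1200}+k^{2400}n^{-1/3})$. By Markov's inequality and a union bound, the window is regular with probability $1-O(k^{-1}+W^2n^{-1/3})$.

Now take two non-zero energies with $|x|\ne|x'|$. Their windows correspond to $2p$ disjoint intervals for $y_s$, and Lemma \ref{signs} applies to the union. Once the signs are replaced, the two truncated matrices are independent given $J_0$ and their diagonals. By Lemma \ref{window} and Theorem \ref{RP}, the processes $\Xi(\xi+J_0kU,\Delta_k)$ at $x$ and $x'$ converge jointly to independent copies of $\mathrm{Sine}_\beta$.

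Let $\varphi\ge0$ on $\R^r$ and $\psi\ge0$ on $\R$ be continuous with compact support, with $\int\psi=1/p$. For a configuration $(\zeta_i)$ put
\[
 \Psi=\sum_i\psi(\zeta_i)\,\varphi\big(p(\zeta_{i+1}-\zeta_i),\dots,p(\zeta_{i+r}-\zeta_{i+r-1})\big).
\]
This is a continuous functional, and its mean under $\mathrm{Sine}_\beta$ is $\int\varphi\,d\nu_{\beta,r}$. Let $\Psi_{x,e}$ be its value on the spectrum of $\xi+J_0kU-ek^{5/2}$, and let $\nu_n$ be the empirical distribution of the vectors (\ref{unfold}). A given eigenvalue contributes to $\Psi_{x,e}$ only for $x$ in an interval of length $O(1/N)$. Integrating over $x$ gives, for fixed $R$,
\[
 \frac12\int_{-1}^1\int_{-R}^R\min(\Psi_{x,e},R)\,\phi(x)\,dx\,de\le\int\varphi\,d\nu_n+o(1).
\]
By the joint convergence, the left side has variance tending to zero, and its mean tends to $\int\varphi\,d\nu_{\beta,r}$ as $n\to\infty$ and then $R\to\infty$. So $\int\varphi\,d\nu_n\ge\int\varphi\,d\nu_{\beta,r}-o(1)$ in probability, for every such $\varphi$. Both measures have mass one, so this implies weak convergence in probability.\qed

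\section{Universality}\label{rp}
This section proves Theorem \ref{RP}. A small Gaussian component is inserted by moment matching. The generating property makes this component isotropic on nearby eigenvectors, and this is where $\beta$ is selected. Dyson Brownian motion then gives the limit.

We may restrict $J_0$ to a compact subset of $(0,\infty)$. We may also replace $\Delta_k$ by a subinterval of length $2k$, which we translate to $\Delta=[-k,k]$. Put
\[
 w=k^{1/100},\qquad T=w^{1/400},\qquad\Lambda=T^{1/2},\qquad T'=\Lambda^{1/400},\qquad \delta=10^{-7}.
\]
Cut the range of $J_0^2k^2$ into intervals of length $pT'$. Constant factors in $k$ play no role below, so it suffices to show that
\begin{equation}\label{goal}
 \Xi\big(\xi+\sqrt{k^2+t}\;\tilde S\circ B,\Delta\big)\to\mathrm{Sine}_\beta,\qquad t=p(T+u),
\end{equation}
for all $u\in[0,T']$ outside a set of relative measure $o(1)$.

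Let $\omega_i=(k^2+|\xi_i|)^{-1}$. By regularity and comparison with integrals,
\begin{equation}\label{reg}
 m_a^0(\zeta):=\sum_{a(i)=a}\frac1{\xi_i-\zeta}=\im\pi+O(k^{-1/5}),\qquad
 \sum_i\omega_i^q\le Ck^{2-2q}\quad(q\ge2),
\end{equation}
for $\Im\zeta\ge k^2/2$ and $|\zeta|\le W^{0.9}$. An event has \emph{overwhelming probability} if it fails with probability $O(k^{-C})$ for every $C$. The symbol $\prec$ denotes a bound that holds with overwhelming probability up to a factor $k^\varepsilon$, for every $\varepsilon>0$.

\subsection{Local law}
Let $g$ be real symmetric with independent centred entries, bounded moments of all orders, and a common off-diagonal variance in $[1,1+1/k]$. Regard $M=\xi+k\,g\circ B$ as a real symmetric matrix made of $\beta\times\beta$ blocks, and put $G=(M-z)^{-1}$ and $\eta=\Im z$. The diagonal blocks $G_{ii}$ are scalars. Define
\[
 m_a=\sum_{a(i)=a}G_{ii},\qquad\zeta_a=z+k^2\sum_c|B_{ac}|^2m_c .
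\]

\begin{lemma}[Local law]\label{local}
Uniformly for $|\Re z|\le3k$ and $k^\delta\le\eta\le W^{0.8}$, with overwhelming probability,
\[
 m_a=\im\pi+O(k^{-1/5})+O_\prec(\eta^{-1/2}),\qquad
 G_{ii}=\frac{1+O_\prec(k^{-1}+\eta^{-1/2})}{\xi_i-\zeta_{a(i)}},\qquad
 \|G_{ij}\|\le C\sqrt{\omega_i\omega_j}.
\]
\end{lemma}

\begin{proof}
Superscripts denote deleted indices. A deletion changes $G$ by a matrix of bounded rank and norm at most $2/\eta$, so it changes $m_a$ by $O(1/\eta)$. Suppose that all $|m_a-\im\pi|\le1$. Then $\|G^{(i)}\|_{HS}^2\le C/\eta$ and $|\xi_i-\zeta_a|^{-1}\le C\omega_i$. Schur's formula and the large deviation bounds for quadratic forms \cite[Chapter 7]{EY} give
\[
 G_{ii}^{-1}=\xi_i-\zeta_{a(i)}+O_\prec(k+k^2\eta^{-1/2}).
\]
This is the second estimate. Summing it with (\ref{reg}) gives the first, which improves on the assumption.

The assumption holds at $\eta=W^{0.8}$ by the resolvent identity, since $\|k\,g\circ B\|\le W^{0.51}$ with overwhelming probability. It therefore holds throughout, by continuity along a fine grid. Finally, for $i\ne j$,
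\[
 G_{ij}=-G_{ii}G_{jj}^{(i)}\big(M_{ij}-M_{i\cdot}G^{(ij)}M_{\cdot j}\big)=O_\prec\big(\omega_i\omega_j(k+k^2\eta^{-1/2})\big).\qedhere
\]
\end{proof}

In particular, for $|E|\le2k$ and $r\ge1$, at most $Crk^\delta$ eigenvalues lie within distance $r$ of $E$. For $r>W^{0.8}$ this follows from the bound on $\|k\,g\circ B\|$.

\subsection{Adding a Gaussian component}
From now on let $M_0=\xi+k\tilde S\circ B$, and let $g$ be an independent GOE matrix with off-diagonal variance $1$. We claim that the matrix in (\ref{goal}) may be replaced by $M_0+\sqrt t\,g\circ B$.

Fix a real $f\in C_c^\infty$ and $E\in\Delta$. Exchange the entries of $\sqrt{1+t/k^2}\,\tilde S$ for those of $\tilde S+k^{-1}\sqrt t\,g$, one at a time. Lemma \ref{local} applies to every intermediate matrix. By the resolvent identity, its bound on $G_{ij}$ survives a change of $O(k^\delta)$ in one entry.

Since $\eta\Im G_{ii}$ increases with $\eta$, for $\eta\le k^\delta$ we have
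\[
 \|(G^2)_{ij}\|\le\eta^{-1}\sqrt{\Im G_{ii}\Im G_{jj}}\le Ck^\delta\eta^{-2}\sqrt{\omega_i\omega_j},\qquad
 \|G_{ij}\|\le Ck^\delta\eta^{-1}\sqrt{\omega_i\omega_j},
\]
where the second bound is obtained by integrating the first. The Helffer--Sj\"ostrand formula now bounds the $q$th derivative of $\exp(\im\Tr f(M-E))$ in the entry $(i,j)$ by $C(k^{1+\delta}\sqrt{\omega_i\omega_j})^q$, for $q\le5$. On the exceptional event a trivial polynomial bound suffices.

Off the diagonal, the first three moments of the exchanged entries agree and the fourth differ by $O(1/k)$. On the diagonal, the means agree and the variances differ by $O(1/k)$. By Taylor's theorem and (\ref{reg}), the expectation changes in total by at most
\[
 Ck^{5\delta}\Big(k^3\big(\textstyle\sum\omega_i^2\big)^2+k^5\big(\sum\omega_i^{5/2}\big)^2+k\sum\omega_i^2+k^3\sum\omega_i^3\Big)=O(k^{5\delta-1}).
\]
This proves the claim.

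\subsection{Isotropy}
Let $\mathcal V$ be the space of families $O=(O_1,\dots,O_p)$ of real $\beta\times\beta$ matrices, with the Hilbert--Schmidt inner product. These are the real-linear maps of $\F^p$ that commute with $A$. Define
\[
 \Phi(O)_a=\sum_cB_{ac}O_cB_{ca}.
\]
This is the block diagonal part of $BOB$. The map $\Phi$ is self-adjoint. Since $B$ is orthogonal, $\Phi(O)=O$ exactly when $O$ commutes with $B$. As the pair is generating, the fixed space $\mathcal C$ of $\Phi$ consists of the right multiplications by elements of $\F$. The orthogonal projection onto $\mathcal C$ is
\[
 \Phi_0(O)_a=\frac1{p\beta}\sum_c\sum_e e\,O_c\,\bar e,
\]
where $e$ runs over left multiplications by the $\beta$ standard units.

Let $O\in\mathcal V$ act on the $i$th block by $O_{a(i)}$. Let $\Pi_E$ be the spectral projection of $M_0$ onto $[E-w,E+w]$.

\begin{lemma}[Quantum ergodicity]\label{QE}
With overwhelming probability, all $E\in\Delta$ outside a set of relative measure $o(1)$ satisfy $\|\Pi_EO\Pi_E\|\le k^{-1/12}$ for every unit vector $O\in\mathcal C^\perp$.
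\end{lemma}

\begin{proof}
Take $M=M_0$ and $z=\im k$, and put $\mathcal T_a=\sum_{a(i)=a}(GOG^*)_{ii}=O(1/k)$. For $a(i)=a$, Schur's formula gives
\[
 (GOG^*)_{ii}=|G_{ii}|^2\big(O_a+M_{i\cdot}G^{(i)}OG^{(i)*}M_{\cdot i}\big)
 =k^2|G_{ii}|^2\big(\Phi(\mathcal T)_a+O_\prec(k^{-3/2})\big).
\]
Here we used the large deviation bound with $\|G^{(i)}OG^{(i)*}\|_{HS}\le Ck^{-3/2}$, and the fact that deleting $i$ changes $\mathcal T$ by $O(k^{-2})$. By Lemma \ref{local}, (\ref{reg}) and Cauchy's estimate for the derivative of $m_a^0$,
\[
 k^2\sum_{a(i)=a}|G_{ii}|^2=1+O(k^{-1/5}),\qquad k^2\sum_{a(i)=a}G_{ii}^2=O(k^{-1/5}).
\]

The first relation gives $\mathcal T-\Phi(\mathcal T)=O(k^{-6/5})$. Since $1-\Phi$ is invertible on $\mathcal C^\perp$, it follows that $\Tr GOG^*O^T=\langle O,\mathcal T\rangle=O(k^{-6/5})$. The same calculation with $G$ in place of $G^*$, and the second relation, give $\Tr GOGO^T=O(k^{-6/5})$. Hence
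\[
 \Tr(\Im G)\,O\,(\Im G)\,O^T=O(k^{-6/5}).
\]
So the matrix elements of $O$ between eigenvectors with eigenvalues in $[-2k,2k]$ have squares summing to $O(k^{4/5})$. The average of $\|\Pi_EO\Pi_E\|_{HS}^2$ over $\Delta$ is therefore $O(wk^{-1/5})=o(k^{-1/6})$. Apply Markov's inequality to a basis of $\mathcal C^\perp$.
\end{proof}

Let $\mathcal G(\cdot)$ be the invariant Hermitian Brownian motion over $\F$, normalised by $\E|\mathcal G_{ij}(t)|^2=t$ for $i\ne j$.

\begin{lemma}[Gaussian truncation]\label{gauss}
Let $w\to\infty$ be any parameter. Let $\xi$ have at most $w^C$ entries, of which at most $rw^{10^{-4}}$ lie in $[-r,r]$, for each $r\ge1$. Let $U$ be a centred Gaussian Hermitian matrix whose covariance is at most a constant times that of $\mathcal G(1)$. Then (\ref{hyp}) holds with probability tending to one, with $\Gamma=\E\,U_{IF}\xi^{-1}U_{FI}$.
\end{lemma}

\begin{proof}
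We have $\sum D_i^{-1}\le Cw^{10^{-4}}\log w$ and $\sum_{|\xi_i|>r}D_i^{-2}\le Cw^{10^{-4}}/r$. The Hilbert--Schmidt norm gives $\E\|U\|_D\le C\sum D_i^{-1}$. For $U=\mathcal G(1)$, Wick's formula gives
\[
 \E\|U_{FF}\|_D^4\le C\Big(\sum D_i^{-1}\Big)^2\sum_{i\in F}D_i^{-2},
\]
and likewise for $F'$. These bounds extend to general $U$ by convexity. By the Gaussian Poincar\'e inequality, each entry of $U_{IF}\xi^{-1}U_{FI}$ has variance at most $C\sum_FD_i^{-2}$. So the same right side bounds the mean square of the last norm in (\ref{hyp}). Markov's inequality finishes the proof.
\end{proof}

We now show that
\begin{equation}\label{iso}
 \Xi(M_0+\sqrt t\,g\circ B,\Delta)\simeq\Xi(M_0+\mathcal G(T+u),\Delta).
\end{equation}
Fix $M_0$ and an energy $E$ as in Lemma \ref{QE}, and let $U=g\circ B$. For real vectors $v,v'$ define $\rho(v,v')\in\mathcal V$ by $\rho(v,v')_a=\sum_{a(i)=a}v(i)v'(i)^T$, so that $\langle O,\rho(v,v')\rangle=v^TOv'$. Direct calculation gives
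\begin{equation}\label{cov}
 \E(v_1^TUv_2)(v_3^TUv_4)=\langle\rho(v_1,v_3),\Phi\rho(v_2,v_4)\rangle+\langle\rho(v_1,v_4),\Phi\rho(v_2,v_3)\rangle .
\end{equation}
The same formula holds for $\mathcal G(1/p)$ with $\Phi_0$ in place of $\Phi$.

For unit vectors in the range of $\Pi_E$, the component of $\rho$ in $\mathcal C^\perp$ is $O(k^{-1/12})$. So the covariances of the compressions of $U$ and $\mathcal G(1/p)$ to this range differ entrywise by $O(k^{-1/6})$. These compressions are Gaussian vectors of dimension $O(w^2)$, and the second is isotropic. Their total variation distance is therefore $O(w^2k^{-1/6})=o(1)$.

Apply Lemma \ref{gauss} to both matrices in an eigenbasis of $M_0$, with diagonal part $M_0-E$. Write $\xi'_j$ for its eigenvalues. For $\mathcal G(1/p)$ the matrix $\Gamma$ is the scalar $b=p^{-1}\sum_F1/\xi'_j$.

For $U$, let $v_1,v_3$ be unit vectors in the range of $\Pi_E$. Sum (\ref{cov}) with weights $1/\xi'_j$ as $v_2=v_4=v$ runs over a real orthonormal eigenbasis for $F$. The second term contributes $O(1/w)$ by Bessel's inequality. In the first, replacing $\Phi$ by $\Phi_0$ costs $O(k^{\delta-1/12}\log k)$, and $\Phi_0\rho(v,v)=1/(p\beta)$. Hence $\|\Gamma-b\|=O(1/w)$.

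Both $\sqrt t$ and $t|b|$ are $o(w^{1/200})$. By Lemma \ref{trunc}, the two spectra near $E$ agree with those of the two compressions, up to the same shift and an error $o(1)$. This proves (\ref{iso}).

\subsection{Relaxation}
The eigenvalues of $V+\mathcal G(t)$ perform Dyson Brownian motion,
\begin{equation}\label{dbm}
 dx_i=\sqrt{2/\beta}\,d\mathcal W_i+\sum_{j\ne i}\frac{dt}{x_i-x_j},
\end{equation}
driven by independent standard Brownian motions $\mathcal W_i$. We use the rigidity theorem of Huang and Landon \cite{HL}, which holds for all $\beta\ge1$ and gives the following in our units. Let $V$ have size $K$ and norm $O(K)$, let $1\le t\le K/\log^2K$, and let $\varepsilon>0$. Except with probability $O(K^{-C})$ for every $C$, the number of eigenvalues of $V+\mathcal G(t)$ in every interval is within $K^\varepsilon$ of its mass under the free convolution. This is the measure whose Stieltjes transform solves $m_t(z)=\Tr(V-z-tm_t(z))^{-1}$. The case $V=0$ gives rigidity for the Gaussian ensemble.

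Take $V=M_0$ and $t=T$. Let $|\Re z|\le2k$ and $0<\Im z\le W^{0.7}$. By Lemma \ref{local}, the map $m\mapsto\Tr(M_0-z-Tm)^{-1}$ sends the disc $|m-\im\pi p|\le1$ into a concentric disc of radius $o(1)$, and has derivative $o(1)$ there. Hence $m_T=\im\pi p+o(1)$ and $m_T'=o(1/T)$.

Fix $E_0\in\Delta$, and fix $\varepsilon>0$ so small that $k^\varepsilon\le\Lambda^{10^{-5}}$. Put $V_1=M_0+\mathcal G(T)$. The free convolution has density $\varrho=p+o(1)$ at $E_0$, and $\Lambda^2=T$. So, with overwhelming probability, the eigenvalues of $V_1$ in $[E_0-\Lambda,E_0+\Lambda]$ lie within $k^\varepsilon$ of consecutive terms of an arithmetic progression with step $1/\varrho$. Moreover $V_1$ has at most $rk^\varepsilon$ eigenvalues within distance $r\ge1$ of any point of this interval.

Let $y$ be the spectrum of an independent Gaussian ensemble of size $\lceil\Lambda^2\rceil$, centred at $E_0$ and with density $\varrho$ there. It has the same two properties. Form $x$ from $y$ by substituting the eigenvalues of $V_1$ in this interval for the corresponding points of $y$, and reordering. Then
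\begin{equation}\label{l2}
 \sum_i(x_i-y_i)^2\le\Lambda k^{3\varepsilon}.
\end{equation}
Let $x(u)$ and $y(u)$ solve (\ref{dbm}) from these initial data, with the same Brownian motions. Put $\Delta'=[E_0-\Lambda/2,E_0+\Lambda/2]$.

The spectra of $V_1$ and $x$ coincide within distance $\Lambda/4$ of any point of $\Delta'$. Apply Lemmas \ref{gauss} and \ref{trunc} around such a point, with $w=\Lambda/4$. For $u\le T'$, the spectrum of $V_1+\mathcal G(u)$ and the configuration $x(u)$ are approximated there by the spectrum of a compression with the same law. The two shifts are $o(w^{1/200})$, so they are absorbed by averaging over an energy interval of length $w^{1/200}/2$. Hence
\begin{equation}\label{swap}
 \Xi(V_1+\mathcal G(u),\Delta')\simeq\Xi(x(u),\Delta').
\end{equation}

Put $r_i=(x_{i+1}-x_i)/(y_{i+1}-y_i)$. The noise cancels in $x-y$, and
\[
 \frac d{du}\sum_i(x_i-y_i)^2=-2\sum_{i<j}\frac{\big((x_j-x_i)-(y_j-y_i)\big)^2}{(x_j-x_i)(y_j-y_i)}
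 \le-2\sum_i\frac{(r_i-1)^2}{r_i}.
\]
Integrate over $[0,T']$ and use (\ref{l2}). For all $u$ outside a set of relative measure $o(1)$, the last sum is at most $\Lambda T'^{-3/4}$. For such $u$, all but $O(\Lambda T'^{-1/2})$ indices satisfy $|r_i-1|\le T'^{-1/8}$.

The configuration $y(u)$ is again a Gaussian ensemble, so its gaps near $E_0$ are $O(k^\varepsilon)$. The exceptional gaps, together with their neighbourhoods of any fixed radius, therefore cover a length $o(\Lambda)$. Off this set, the piecewise linear map sending $y_i(u)$ to $x_i(u)$ has slope $1+o(1)$. By (\ref{l2}) it moves every point by $o(\Lambda)$. So it preserves the uniform law on $\Delta'$ up to $o(1)$ in total variation, and is asymptotically a translation near a typical point. Thus
\[
 \Xi(x(u),\Delta')\simeq\Xi(y(u),\Delta')\to\mathrm{Sine}_\beta .
\]
Averaging over $E_0$, and using Fubini's theorem, (\ref{swap}) and (\ref{iso}), gives (\ref{goal}). This completes the proof of Theorem \ref{RP}, and with it those of Theorems \ref{effective} and \ref{main}.\qed

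\section{Discussion and open questions}\label{dis}
\subsection{Identically distributed couplings}
Theorem \ref{main} is unaffected by a perturbation of norm $o(\mu/N)$ that respects the symmetry class. Adding a small multiple of the ensemble of \cite{KLW} therefore gives a non-degenerate Gaussian measure on all Hamiltonians of the form (\ref{klw}) with the same statistics. So neither locality, nor the local dimension two, nor the small number of parameters is an obstacle to any of the three limits. Our proof does, however, rely on the separation of scales in (\ref{scales}) and on the exact flatness of the Hadamard transform. Whether the limits hold for identically distributed couplings is open.

\subsection{Stronger mixing}
The independence of the signs is obtained by spending the $n$ fields $h_d$ on a window of at most $n^{1/200}$ levels. It would be interesting to allow $\kappa$ to grow exponentially, since the window would then contain far more levels than there are parameters. In the present range we expect each eigenstate to be concentrated on roughly $\kappa^2$ unperturbed states, as in the non-ergodic phase of the Rosenzweig--Porter model \cite{vSW}, and we make no claim of thermalisation. It also remains open to find a qubit chain with provable random matrix statistics whose spectrum is not divided into bands.

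\section*{Appendix}
\appendix
\section{Proof of the truncation lemma}\label{app}
Write $\mathcal M=\xi+kU$ and let $|\lambda|\le w^{1/200}$. Then
\[
 \mathcal M_{FF}-\lambda=D^{1/2}(\sgn\xi+R)D^{1/2},\qquad\|R\|\le2w^{1/200-1/5}.
\]
So this block is invertible and has the same inertia as $\xi_F$. The self-energy $\Sigma=k^2U_{IF}(\mathcal M_{FF}-\lambda)^{-1}U_{FI}$ satisfies
\[
 \|\Sigma-k^2\Gamma\|_D\le k^2w^{-1/5}+2k^2\|U\|_D^2\|R\|\le\theta:=5w^{-0.145}.
\]
The number of negative eigenvalues of $\mathcal M-\lambda$ is the sum of the numbers for $\mathcal M_{FF}-\lambda$ and for the Schur complement $\mathcal M_{II}-\lambda-\Sigma$. The latter lies between the two matrices
\[
 \mathcal M_{II}-\lambda-k^2b\pm\big(k^2\|\Gamma-b\|+\theta D\big).
\]
It remains to bound the effect of the term $\theta D$.

Let $v$ be a unit eigenvector of $\mathcal M_{II}+\theta'D$, where $|\theta'|\le\theta$, with eigenvalue $|\lambda'|\le2w^{1/200}$. Put $v'=D^{1/2}v$ and $I'=I\setminus F'$, so that $\|v'_{I'}\|^2\le w^{1/20}$. The rows of the eigenvalue equation indexed by $F'$ read
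\[
 \big(\sgn\xi+\theta'-\lambda'D^{-1}+kD^{-1/2}U_{F'F'}D^{-1/2}\big)v'_{F'}=-kD^{-1/2}U_{F'I'}D^{-1/2}v'_{I'} .
\]
The matrix on the left has an inverse of norm at most $2$. Therefore
\[
 \langle v,Dv\rangle\le w^{1/20}\big(1+4k^2w^{1/25}\big)\le5w^{1/10}.
\]
By first-order perturbation theory, this bounds the speed in $\theta'$ of every eigenvalue while it lies in $[-2w^{1/200},2w^{1/200}]$. Such eigenvalues move by at most $5\theta w^{1/10}\le w^{-1/40}$, which proves the lemma.\qed

\end{document}
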